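# On the critical level for the excursion sets of isotropic Gaussian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a continuous isotropic Gaussian field on $\mathbb R^d$, and let $A$ be the sum of the standard deviations of its dyadic frequency components. We prove that (i) for $d\ge4$, the threshold for crossings of large annuli by $\{f>\ell\}$ is comparable to $A$, and (ii) for all large $d$, so is the threshold for an unbounded component. The constants depend only on $d$. No positivity, rate of decay or regular variation of the covariance is assumed. Thus $A<\infty$ is necessary and sufficient for these thresholds to be finite. Statement (i) also holds for $d=3$ when the spectral density is radially nonincreasing.

*Keywords:* Gaussian fields, excursion sets, percolation, long-range dependence.

*AMS subject classification:* Primary 60G60; Secondary 60K35, 60G15.

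## 1. Introduction and main results

Muirhead and Severo [MS] study percolation for centered, stationary, continuous Gaussian fields $f$ on $\mathbb R^d$ with covariance
$$K(x)=\int e^{ix\cdot\xi}\,\mu(d\xi),$$
where the spectral measure $\mu$ is rotation invariant. We consider all such fields with $d\ge3$ and $\mu(\{0\})=0$. The last condition only removes a random additive constant.

Write $B(x,r)$ for a closed ball, and call a compact connected set a *continuum*. The height of the best crossing of an annulus is
$$T_R:=\sup\Big\{\min_\Gamma f:\ \Gamma\text{ is a continuum meeting }B(0,R)\text{ and }\{|x|\ge2R\}\Big\}.$$
Up to a change of sign, two of the critical levels in [MS] are
$$\ell_c:=\sup\big\{\ell:\ P(\{f>\ell\}\text{ has an unbounded component})>0\big\},$$
$$\ell_*:=\inf\Big\{\ell:\ \lim_{R\to\infty}P(T_R>\ell)=0\Big\}.$$
Clearly $\ell_c\le\ell_*\le\infty$.

The question of which fields have a finite critical level goes back to Molchanov and Stepanov [MSt]. Finiteness is known for the lattice free field [BLM, RS]. Muirhead [M1] proves it whenever $|K(x)|=O((\log|x|)^{-\gamma})$ with $\gamma>3$. For regularly varying covariances with a suitable finite-range approximation, [MS] proves $\ell_*<\infty$ when $K(x)\sim(\log|x|)^{-\gamma}$ and $\gamma>1$. The case $\gamma\le1$, $d\ge3$ is left undecided there.

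Lower bounds depend on the dimension. In the plane, $\ell_c=0$ under mild assumptions [MRV]. For $d\ge3$, Duminil-Copin, Rivera, Rodriguez and Vanneuville [DRRV] prove $\ell_c>0$ for a class of positively correlated fields with fast decay. Ding, Gwynne and Zhuang [DGZ] find paths of thick points of the log-correlated field in high dimensions.

Our aim is to determine the order of the critical level of each individual field. For $k\in\mathbb Z$, put
$$a_k:=\mu\{2^{-k}\le|\xi|<2^{1-k}\}^{1/2},\qquad A_R:=\sum_{2^k\le R}a_k,\qquad A:=\sum_{k\in\mathbb Z}a_k.$$
We always have $\sum a_k^2<\infty$, but $A$ may be infinite. Below, $c,C$ are positive absolute constants, and $c_d,C_d$ depend only on $d$. Our lower bound for crossings uses the following condition.

**(H)** Either $d\ge4$, or $d=3$ and $\mu$ is the projection of a rotation-invariant measure on $\mathbb R^4$.

Every radially nonincreasing density on $\mathbb R^3$ satisfies (H). Indeed, it is a mixture of uniform distributions on balls, and these are projections of uniform distributions on spheres in $\mathbb R^5$.

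**Theorem 1.1.** *For every $d\ge3$,*
$$\limsup_{R\to\infty}\big(T_R-C\sqrt{d\log d}\,A_R\big)\le0\quad\text{a.s.}\tag{1.1}$$
*If (H) holds, then for every $R>0$,*
$$P\big(T_R\ge c_dA_{c_dR}\big)\ge\tfrac12.\tag{1.2}$$
*Consequently, under (H),*
$$c_dA\le\ell_*\le C\sqrt{d\log d}\,A,$$
*and $\ell_*$ is finite if and only if $A$ is finite.*

In high dimensions the same criterion decides whether there are unbounded components at every level.

**Theorem 1.2.** *There is an absolute constant $d_0$ such that, for $d\ge d_0$,*
$$c\,\frac{\sqrt d}{\log d}\,A\le\ell_c\le C\sqrt{d\log d}\,A.$$
*If $A=\infty$, then almost surely $\{f>\ell\}$ has an unbounded component for every $\ell$.*

For example, suppose that $\mu$ has density $|\xi|^{-d}|\log|\xi||^{-1-\gamma}$ on a small ball and vanishes elsewhere. Then $K(x)\asymp(\log|x|)^{-\gamma}$ and $a_k\asymp k^{-(1+\gamma)/2}$. Hence, in every dimension $d\ge3$, $\ell_*$ is finite exactly when $\gamma>1$.

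In general, however, the asymptotic decay of $K$ does not decide the question. For $|x|\asymp2^n$, Lemma 2.1 below gives
$$K(x)=\sum_{k\ge n}a_k^2+O\Big(\sum_ka_k^2\,2^{-|k-n|}\Big).$$
Take first $a_k=1/k$ for $k\ge1$. Take next $a_{k_j}^2=1/k_j-1/k_{j+1}$ at $k_j=\lfloor e^{\sqrt j}\rfloor$ for large $j$. In each case let the other $a_k$ vanish. Both fields have $K(x)\sim1/\log_2|x|$, but $A=\infty$ for the first and $A<\infty$ for the second.

We do not prove the lower bound for $\ell_c$ when $d<d_0$, or for $\ell_*$ when (H) fails. For the fields where $\ell_c=\ell_*$ is known [S, M2], Theorem 1.1 also determines the order of $\ell_c$.

The upper bound averages $f$ over a Cantor subset of a crossing. This is a version of the embedded binary trees of Sznitman [Sz] and Ráth [R]. The two lower bounds use different methods. For Theorem 1.1, we couple two copies of $f$ so that their sum is large at every point of a random surface, and then apply planar duality. The idea of improving on a plane by using a third direction appears in [CR, DRRV]. Our coupling lets the gains from different scales be added without loss. For Theorem 1.2, we push a plane along the gradients of selected frequency components. As in [DGZ], the high dimension makes the gain exceed the cost of the remaining scales.

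Section 2 contains the estimate for Cantor averages. Theorems 1.1 and 1.2 are proved in Sections 3 and 4.

## 2. Preliminaries

We use two standard facts.

*Gaussian concentration* [B]. Let $g$ be a Gaussian field with Cameron–Martin space $H$. If $|F(g+h)-F(g)|\le s\|h\|_H$ for all $h\in H$, then $P(F(g)-EF(g)>t)\le e^{-t^2/2s^2}$. For a continuous linear functional $\zeta$, one has $|\zeta h|\le\operatorname{Var}(\zeta g)^{1/2}\|h\|_H$.

*Planar duality.* Let $F$ be a closed subset of a rectangle. Either $F$ contains a continuum joining the top and bottom sides, or its complement contains a path joining the left and right sides.

### 2.1. Frequency components

Restricting $\mu$ to the dyadic shells gives a decomposition $f=\sum_kf_k$ into independent smooth stationary fields. By the Itô–Nisio theorem, the series converges locally uniformly almost surely. When $a_k>0$, write
$$f_k(x)=a_k\,g_k(x/\lambda_k),\qquad\lambda_k:=\sqrt d\,2^k.$$
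The spectral measure of $g_k$ is a rotation-invariant probability measure on $\{\sqrt d\le|\xi|<2\sqrt d\}$. We call any such field a *unit wave*.

Let $\mathcal L_y$ be the set of functionals $u\mapsto\pm\partial_{v_1}\cdots\partial_{v_i}u(x)$, where $0\le i\le3$, the $v_l$ are unit vectors, and $x\in B(y,3)$. Put $\|u\|_y:=\sup_{\zeta\in\mathcal L_y}\zeta u$. Norms of derivative tensors are operator norms.

**Lemma 2.1.** *Let $g$ be a unit wave, $\zeta\in\mathcal L_y$ and $\zeta'\in\mathcal L_{y'}$. Then*

1. *$\operatorname{Var}(\zeta g)\le C$;*
2. *$|\operatorname{Cov}(\zeta g,\zeta'g)|\le Cd^3/|y-y'|$ if $|y-y'|\ge12$;*
3. *$E\|g\|_0\le C\sqrt d$ and $E|\nabla g(0)|\ge\sqrt d/2$.*

*Proof.* If $\omega$ is uniform on the unit sphere, then $E\omega_1^{2i}\le Cd^{-i}$ for $i\le4$. By Hölder's inequality, all directional derivatives of $g$ of order at most four have variance at most $C$. This proves (1).

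It also shows that the canonical metric of the process $\zeta g$ is at most $C$ times the Euclidean metric in $(x,v_1,v_2,v_3)$. These parameters lie in a ball of radius $4$ in $\mathbb R^{4d}$, so Dudley's entropy bound gives $E\|g\|_0\le C\sqrt d$. The coordinates of $\nabla g(0)$ are independent, with a common variance of at least one. This completes (3).

Up to a factor of modulus one, the covariance in (2) equals $E[p(\xi)e^{i\xi\cdot x}]$. Here $\xi$ has the spectral law, $p$ is a product of at most six unit linear forms, and $|x|\ge|y-y'|/2$. Condition on $|\xi|=s$ and put $t=\xi\cdot x/(s|x|)$.

The conditional mean of $p$ given $t$ is a polynomial of degree at most six, bounded by $64d^3$ on $[-1,1]$. The density of $t$ is proportional to $(1-t^2)^{(d-3)/2}$, so it is unimodal and at most $\sqrt d$. Their product has total variation at most $Cd^{7/2}$ on $\mathbb R$. Its Fourier transform at $s|x|$ is therefore at most $Cd^3/|x|$ in modulus. ∎

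### 2.2. A general bound for Cantor averages

Given $R>0$, put $r_p:=8^{-p}R/100$. An *$R$-family* consists of points $x_\tau\in B(0,R)$, indexed by finite binary words, such that
$$x_{\tau0}=x_\tau,\qquad|x_{\tau1}-x_\tau|=r_{|\tau|}.$$
For an infinite word $\sigma$, let $x_\sigma$ be the limit along its prefixes. If $\sigma$ extends $\tau$, and the longest common prefix of $\sigma$ and $\sigma'$ has length $p$, then
$$|x_\sigma-x_\tau|\le\tfrac87r_{|\tau|},\qquad|x_\sigma-x_{\sigma'}|\ge\tfrac57r_p.\tag{2.1}$$
We write $d\sigma$ for fair coin-tossing measure.

Let $\Gamma$ be a continuum of diameter at least $R/50$. From any of its points, every distance up to $r_0$ is attained in $\Gamma$. Hence $\Gamma$ contains an $R$-family if it lies in $B(0,R)$ or meets $B(0,R/2)$.

For $N\ge2$, a set is *$N$-doubling* if its intersection with any ball can be covered by $N$ balls of half the radius. Such a set has at most $N^{3+\log_2(s/r)}$ points that are $r$-separated and lie in a ball of radius $s\ge r$. Put
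$$b_N:=C\sqrt{\log N\,\log d},$$
with $C$ sufficiently large.

**Lemma 2.2.** *Let $g$ be a unit wave and $X(y)=\Phi(g(y+\cdot))$, where $|\Phi(u)-\Phi(v)|\le\|u-v\|_0$. Let $Z$ be a deterministic, $1/d$-separated, $N$-doubling set, and let $R\ge1$. There is a random variable $\Theta\ge0$ with $\|\Theta\|_{L^2}\le C_dR^{-1/6}$ such that*
$$\int X(y_\sigma)\,d\sigma\le EX(0)+b_N+\Theta$$
*for all $R$-families $x$ and all measurable choices of $y_\sigma\in Z\cap B(x_\sigma,1)$.*

*Proof.* The variables $X(y)-EX(0)$ are centered, and they are sub-Gaussian with an absolute constant by Lemma 2.1. If $r_0<8d^3$, only $C_d$ points of $Z$ can occur, and we take $\Theta$ to be the maximum of $|X(y)-EX(0)|$ over them.

Otherwise, choose $n\ge1$ with $d^3\le r_n<8d^3$. For $p\le n$, fix a maximal $r_p$-separated subset $Z_p$ of $Z$. Given $x$ and $y$, choose for each word $\tau$ of length $p\le n$ a point $z_\tau\in Z_p$ within $r_p$ of $y_{\tau00\cdots}$. Then
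$$|z_\tau-x_\tau|\le2r_p,\qquad|z_{\tau i}-z_\tau|\le26r_{p+1}.$$
There are at most $N^C$ choices for the root, and at most $N^C$ choices for each child given its parent. So at most $\exp(C2^n\log N)$ arrays $z$ can occur.

Let $X^*(w)$ be the maximum of $X$ on $Z\cap B(w,5r_n)$. This set has at most $N^{C\log d}$ points, so
$$EX^*(w)\le EX(0)+b_N/2.$$
By (2.1),
$$\int X(y_\sigma)\,d\sigma\le F_z:=2^{-n}\sum_{|\tau|=n}X^*(z_\tau).$$

The square of the Cameron–Martin Lipschitz constant of $F_z$ is at most the supremum of $\operatorname{Var}(2^{-n}\sum_\tau\zeta_\tau g)$. Here $\zeta_\tau$ ranges over $\mathcal L_y$ with $y\in B(z_\tau,5r_n)$. If the longest common prefix of two words has length $n-j$ with $j\ge2$, their balls are at distance at least $r_{n-j}/3$. Lemma 2.1 therefore bounds the variance by
$$C2^{-n}\Big(1+\sum_{j\ge2}2^j8^{-j}\Big)\le C2^{-n}.$$
Set $\Theta:=(\max_zF_z-EX(0)-b_N)_+$. Concentration and a union bound give $P(\Theta>t)\le e^{-c2^nt^2}$. Finally, $2^{-n/2}\le C_dR^{-1/6}$. ∎

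Call an index $k$ *fine at $R$* if $\lambda_k\le R/600$, and *coarse* otherwise. Let $k$ be fine, and let $\mathcal E$ be a closed $N$-doubling set independent of $f_k$. Apply Lemma 2.2, conditionally on $\mathcal E$, to a maximal $1/d$-separated subset of $\mathcal E/\lambda_k$ and to
$$X(y)=\tfrac12\big(\pm g_k(y)+\|g_k\|_y/d\big).$$
Since $\pm g_k(x)\le2X(y)$ for $|x-y|\le1/d$, every $R$-family in $\mathcal E$ satisfies
$$\Big|\int f_k(x_\sigma)\,d\sigma\Big|\le a_k(Cb_N+\Theta_{k,R}),\qquad\|\Theta_{k,R}\|_{L^2}\le C_d(2^k/R)^{1/6}.\tag{2.2}$$

**Lemma 2.3.** *Let the variables $\Theta_{k,R}\ge0$ satisfy the $L^2$ bound in (2.2). Almost surely, as $R\to\infty$ along powers of two,*
$$\sum_{k\text{ fine}}a_k\Theta_{k,R}\to0,\qquad\sup_{B(0,R)}\Big|\sum_{k\text{ coarse}}f_k\Big|\to0.$$

*Proof.* Write $R=2^n$. The first sum has $L^2$ norm at most $C_d\sum_ka_k2^{-|n-k|/6}$. By Young's inequality this is square summable in $n$, which gives almost sure convergence.

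The second quantity is at most
$$\Big|\sum_{k\text{ coarse}}f_k(0)\Big|+\sum_{k\text{ coarse}}a_k\frac R{\lambda_k}\sup_{B(0,600)}|\nabla g_k|.$$
The first term is a tail of a convergent series. The other has $L^2$ norm at most $C_d\sum_ka_k2^{-|n-k|}$, and is handled as before. ∎

## 3. Crossings of large annuli

*Proof of the upper bound in Theorem 1.1.* Given $R'$, choose a power of two $R\in[2R',4R')$. Every continuum $\Gamma$ in the definition of $T_{R'}$ contains an $R$-family. Apply (2.2) with $\mathcal E=\mathbb R^d$ and $N=5^d$, and then Lemma 2.3. Uniformly in $\Gamma$,
$$\min_\Gamma f\le\int f(x_\sigma)\,d\sigma\le C\sqrt{d\log d}\,A_{R'}+o(1).$$
This is (1.1). ∎

The coupling for the lower bound is built first for one Gaussian variable and then for white noise.

**Lemma 3.1.** *There are standard normal variables $G^+,G^-$ on a common probability space such that $1\le|G^++G^-|\le4$.*

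*Proof.* It suffices to couple standard normals $G,G'$ with $1\le|G-G'|\le4$. Give them the same residue $x\in[-\frac12,\frac12)$ modulo one. Conditionally on $x$, each must have weights proportional to $p_j=e^{-(x+j)^2/2}$ on $x+\mathbb Z$. We construct a symmetric nonnegative matrix $(e_{ij})$ with row sums $p_j$, supported on $1\le|i-j|\le4$.

For $j\ge2$, set
$$e_{j,j+1}:=p_{j+1}-p_{j+2}+p_{j+3}-\cdots\in[0,p_{j+1}].$$
Do the same on the negative side. This exhausts the weight at all $|j|\ge3$.

Five nonnegative weights remain. They include $p_{-1},p_0,p_1$, and the largest is $p_0$. Since
$$p_1+p_{-1}=2e^{-1/2}p_0\cosh x>p_0,$$
none exceeds half of their total. Lay them out as consecutive arcs of a circle and match antipodal points. No arc is matched with itself, so this supplies the remaining entries. ∎

For $j=0,1,2$, let $\mathcal N_j(\varepsilon)$ be the set of points of $\mathbb R^3$ with at least $3-j$ coordinates within $\varepsilon$ of an integer. Put $\mathcal N_{-1}(\varepsilon)=\varnothing$. The set $\mathcal K:=\mathcal N_2(0)$ is the union of the faces of the unit lattice cubes.

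**Lemma 3.2.** *There are two white noises $W^\pm$ on $\mathbb R^3$, a random function $u$ and a random homeomorphism $\Psi$ of $\mathbb R^3$ such that*
$$W^++W^-=u,\qquad|u|\le C,\qquad|\Psi(x)-x|\le1,$$
*and $u\ge c$ on the $c$-neighborhood of $\Psi(\mathcal K)$.*

*Proof.* We treat vertices, edges and faces in rounds $j=0,1,2$. Start with $u_{-1}=0$, $\Psi_{-1}=\mathrm{id}$ and $\varepsilon_{-1}=1/10$. After round $j$ we will have
$$u_j\circ\Psi_j\ge0\ \text{ on }\mathcal N_2(\varepsilon_j),\qquad u_j\circ\Psi_j\ge c\ \text{ on }\mathcal N_j(\varepsilon_j).\tag{3.1}$$

*Construction of round $j$.* Write $\varepsilon=\varepsilon_{j-1}$, let $\delta$ be a small absolute multiple of $\varepsilon$, and put $\varepsilon_j=\delta/4$. Near each $j$-dimensional lattice cell $Q$, use tangential and normal coordinates $(t,z)\in[0,1]^j\times\mathbb R^{3-j}$. Let $\tau(t)$ be the distance from $t$ to the boundary of $[0,1]^j$, with $\tau=\infty$ if $j=0$. Define
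$$D_Q:=\{\tau>\varepsilon/4,\ |z|_\infty<\varepsilon/8\},$$
$$L_Q^\pm:=\{\tau\ge\varepsilon/2,\ \delta/2\le\pm z_i\le3\delta/2\text{ for all }i\}.$$
The sets $D_Q$ are disjoint, and $L_Q^\pm\subset D_Q$.

Let $e_Q$ be the function $(1_{L_Q^+}-1_{L_Q^-})\circ\Psi_{j-1}^{-1}$, normalized in $L^2$. These functions are orthonormal. All the maps $\Psi_j$ will be $8$-bi-Lipschitz, so the normalizing factors lie between two positive absolute constants.

Take fresh independent pairs $(G_Q^+,G_Q^-)$ from Lemma 3.1. Take also a fresh white noise, and let $V_j$ be its projection onto the orthogonal complement of the $e_Q$. Set
$$W_j^\pm:=\sum_QG_Q^\pm e_Q\pm V_j,\qquad u_j:=u_{j-1}+\sum_Q(G_Q^++G_Q^-)e_Q.$$
Conditionally on the earlier rounds, each of $W_j^+$ and $W_j^-$ is a white noise.

Let $s_Q$ be the sign of $G_Q^++G_Q^-$. Choose a $(C/\varepsilon)$-Lipschitz function $0\le\chi_Q\le1$, supported in $D_Q$ and equal to one on $\{\tau\ge\varepsilon/2,\ |z|_\infty\le\varepsilon/16\}$. On $D_Q$, define
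$$\psi(t,z):=\big(t,\ z+s_Q\delta\chi_Q(t,z)(1,\dots,1)\big),$$
and let $\psi$ be the identity elsewhere. For small $\delta/\varepsilon$, the map $\psi-\mathrm{id}$ is $\frac12$-Lipschitz. Thus $\psi$ is a $2$-bi-Lipschitz homeomorphism preserving each $D_Q$. Put $\Psi_j:=\Psi_{j-1}\circ\psi$.

*Verification of (3.1).* For some coefficients $c_Q\ge c$,
$$u_j(\Psi_jx)=u_{j-1}(\Psi_{j-1}\psi x)+\sum_Qc_Q\big(1_{L_Q^{s_Q}}-1_{L_Q^{-s_Q}}\big)(\psi x).\tag{3.2}$$
Let $x\in\mathcal N_2(\delta/4)$. Then $\psi x\in\mathcal N_2(\varepsilon)$, so the first term is nonnegative. If $x\in D_Q$, one of its normal coordinates satisfies $|z_i|\le\delta/4$. The same coordinate of $\psi x$ satisfies $s_Qz_i\ge-\delta/4$. Hence $\psi x\notin L_Q^{-s_Q}$, and the sum is nonnegative too.

Now let $x\in\mathcal N_j(\delta/4)$. For some $Q$ we can write $x=(t,z)$ with $|z|_\infty\le\delta/4$. If $\tau(t)\ge\varepsilon/2$, then $\psi x\in L_Q^{s_Q}$, and the sum in (3.2) is at least $c$. Otherwise $\psi x\in\mathcal N_{j-1}(\varepsilon)$, and the first term is at least $c$. This proves (3.1).

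Finally, take $W^\pm=3^{-1/2}\sum_jW_j^\pm$, $u=3^{-1/2}u_2$ and $\Psi=\Psi_2$. For each choice of sign, the three summands are independent white noises. Since $\Psi^{-1}$ is $8$-Lipschitz, (3.1) with $j=2$ gives the assertion. ∎

Choose a nonnegative Schwartz function $q$ on $\mathbb R^3$, with integral one and compactly supported Fourier transform. After concentrating it sufficiently near the origin, the fields $w^\pm:=q*W^\pm$ satisfy
$$w^++w^-\ge c_0\quad\text{on the $c_0$-neighborhood of }\Psi(\mathcal K).\tag{3.3}$$
They are smooth stationary Gaussian fields with the same law, and their spectral density is at most $C1_{B(0,C_0)}$. Here $c_0$ and $C_0$ are absolute.

*Proof of the lower bound in Theorem 1.1.* Suppose first that $d\ge4$. The projection to $\mathbb R^3$ of the uniform distribution on the sphere of radius $s$ has density
$$c_ds^{-3}(1-|\xi|^2/s^2)^{(d-5)/2},\qquad|\xi|<s.$$
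Therefore the spectral measure of $f|_{\mathbb R^3}$ dominates
$$c_d\sum_ka_k^2\,2^{3k}\,1_{B(0,2^{-k-1})}(\xi)\,d\xi.\tag{3.4}$$
If $d=3$, the same holds with the coefficients $\tilde a_k$ of the measure on $\mathbb R^4$ given by (H). Moreover $a_k^2\le C\sum_{j\le k}8^{j-k}\tilde a_j^2$, and so $A_R\le C\sum_{2^k\le R}\tilde a_k$. It is thus enough to argue in $\mathbb R^3$ from (3.4).

Put $L_k:=C_02^{k+1}$, and fix an integer $m\ge1$ with $6\cdot2^{-m}<c_0$. Let $S$ be a finite set of indices at mutual distance at least $m$, with $L_k\le R/200$ for $k\in S$. Take independent copies $(w_k^\pm,\Psi_k)$ of the objects in (3.3).

By (3.4), for a small $\alpha>0$ depending only on $d$, there is an independent continuous centered Gaussian field $f'$ such that both
$$f^\pm:=\alpha\sum_{k\in S}a_kw_k^\pm(\cdot/L_k)\pm f'$$
have the law of $f|_{\mathbb R^3}$. Set $\ell:=\frac12\alpha c_0\sum_{k\in S}a_k$.

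We next construct a surface on which $f^++f^-\ge2\ell$. Start with the inclusion map of the square $\mathcal Q=[-0.8R,0.8R]^2\times\{0\}$, and process $k\in S$ in decreasing order. At scale $k$, modify the current continuous map as follows.

1. Approximate it within $L_k/10$ by a smooth map that misses the centers of the cubes of the lattice $L_k\mathbb Z^3$. A smooth image of a square has zero volume, so almost every small translate misses them.
2. In each cube, project radially from the center onto the boundary. This gives a continuous map into $L_k\mathcal K$.
3. Apply $x\mapsto L_k\Psi_k(x/L_k)$.

These steps move each point by at most $3L_k$. All later scales together move it by at most $6\cdot2^{-m}L_k<c_0L_k$. By (3.3), the final map $\varphi:\mathcal Q\to\mathbb R^3$ therefore satisfies
$$|\varphi(x)-x|\le0.03R,\qquad(f^++f^-)\circ\varphi\ge2\ell.$$

Apply planar duality to $\{f^+\circ\varphi\le\ell\}$. Either $f^+\circ\varphi>\ell$ on a left-right path of $\mathcal Q$, or $f^-\circ\varphi\ge\ell$ on a top-bottom continuum.

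Let $p=(-1.3R,0,0)$. The image of the left side lies in $B(p,R)$, and the image of the right side lies outside $B(p,2R)$. In the first case, the crossing height of $f^+$ for the annulus centered at $p$ is therefore at least $\ell$. In the second case, the same is true of $f^-$ with center $(0,-1.3R,0)$. By stationarity,
$$2P(T_R\ge\ell)\ge1.$$

Any finite set of indices has a residue class modulo $m$ carrying at least a fraction $1/m$ of its sum $\sum a_k$. Exhausting $\{k:L_k\le R/200\}$ by finite sets proves (1.2). The bounds for $\ell_*$ follow from (1.1) and (1.2). ∎

Since $T_R\le\max_{B(0,R)}f<\infty$, (1.2) also shows that under (H),
$$A_R<\infty\quad\text{for every }R.\tag{3.5}$$

## 4. Unbounded components in high dimensions

The upper bound in Theorem 1.2 follows from $\ell_c\le\ell_*$. For the rest of this section, $d$ is larger than a suitable absolute constant.

### 4.1. Deforming a plane

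Let $g$ be a unit wave. By Lemma 2.1 we can fix $D=C\sqrt d\ge\sqrt d$, independent of the law of $g$, with $E\|g\|_0\le D/2$. Define
$$\mathcal B:=B(0,1)\cup\Big\{x:\max_{0\le i\le3}|\nabla^ig(x)|\ge D\Big\}.$$
Take a smooth probability density supported in $B(0,1/2)$ whose gradient has $L^1$ norm at most $4d$. A mollification of the uniform density on $B(0,1/4)$ will do. Let $\theta$ be its convolution with $\min\{1,(\operatorname{dist}(\cdot,\mathcal B)-\frac12)_+\}$.

Then $\theta=0$ on $\mathcal B$, and $\theta=1$ at distance at least $2$ from $\mathcal B$. Also $|\nabla\theta|\le1$ and $|\nabla^2\theta|\le4d$. The vector field $h:=\theta\nabla g/(4D)$ thus satisfies
$$|h|\le\tfrac14,\qquad|\nabla h|\le\tfrac12,\qquad|\nabla^2h|\le2d,\qquad h=0\text{ on }B(0,1).\tag{4.1}$$

To measure the gain from moving along $h$, set
$$Y(y):=g(y)+\frac{\sqrt d\,|\nabla g(y)|-d/4}{8D}-1-6\big(\|g\|_y-D/2\big)_+.$$
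This functional is $8$-Lipschitz for $\|\cdot\|_y$. Concentration bounds the mean of its last term by an absolute constant. Hence Lemma 2.1 gives
$$EY(0)\ge\frac d{32D}-C\ge c\sqrt d.\tag{4.2}$$

**Lemma 4.1.** *If $|y|\ge5$, $|w-y|\le1/d$ and $|x-w-h(w)|\le d^{-2}$, then $g(x)\ge Y(y)$.*

*Proof.* If $\|g\|_y\ge D$, then
$$Y(y)\le2\|g\|_y-3\|g\|_y\le g(x).$$
Otherwise $B(y,3)$ misses $\mathcal B$, so $\theta(w)=1$. Taylor's formula and the inequality $t^2\ge\sqrt d\,t-d/4$ give
$$g(w+h(w))\ge g(w)+\frac{|\nabla g(w)|^2}{8D}\ge g(w)+\frac{\sqrt d\,|\nabla g(w)|-d/4}{8D}.$$
Replacing $w+h(w)$ by $x$ on the left, and $w$ by $y$ on the right, costs at most $CD/d\le1$. ∎

Put $m:=\lceil2\log_2d\rceil$. Let $k_1<k_2<\cdots$ be indices with $a_{k_j}>0$ and gaps larger than $m$. Write $\Lambda_j:=\lambda_{k_j}$, so that $\Lambda_{j+1}\ge d^2\Lambda_j$. Construct $h_j$ from $g_{k_j}$ as above, and set
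$$\psi_j(x):=x+\Lambda_jh_j(x/\Lambda_j).$$
If the sequence is finite, continue it with $\psi_j=\mathrm{id}$ and $\Lambda_j=\infty$.

By (4.1), $\psi_j$ is a diffeomorphism that multiplies distances by a factor in $[\frac12,\frac32]$. It moves points by at most $\Lambda_j/4$ and fixes $B(0,\Lambda_j)$ pointwise. The compositions $\psi_j\circ\cdots\circ\psi_i$ and their inverses therefore stabilize on bounded sets as $i\to\infty$. Call the limiting diffeomorphism $\Xi_j$. For a coordinate plane $\Pi$, put
$$\Sigma_j:=\Xi_j(\Pi).$$
Note that $\Sigma_{j+1}$ is independent of $g_{k_j}$.

**Lemma 4.2.** *Every $\Sigma_j$ is $N$-doubling for an absolute constant $N$.*

*Proof.* We use the tangent-plane condition from Federer's theory of reach [F]. Call a surface $\Sigma$ *$\kappa$-flat* if
$$\operatorname{dist}(y-x,T_x\Sigma)\le\kappa|y-x|^2\qquad\text{for all }x,y\in\Sigma.$$
By Taylor's formula and (4.1), $\psi_j$ maps a $\kappa$-flat surface to a $(6\kappa+4d/\Lambda_j)$-flat surface. Induction for finite compositions, followed by stabilization, shows that $\Sigma_j$ is $(8d/\Lambda_j)$-flat.

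Fix a ball $B(x,r)$. Let $i\ge j$ be the least index with $r\le\Lambda_{i+1}/(3000d)$, and put $\chi:=\psi_j\circ\cdots\circ\psi_{i-1}$. If $i=j$, this is the identity. If $i>j$, it moves points by at most $\Lambda_{i-1}/2\le r/20$.

The preimage of $\Sigma_j\cap B(x,r)$ under $\chi\circ\psi_i$ therefore lies in $\Sigma_{i+1}$ and in a ball of radius $3r$. By flatness, it lies within $r/8$ of a two-dimensional disc of radius $6r$. So an absolute number of balls of radius $r/4$ cover it. The image of each such ball lies in a ball of radius $3r/8+r/20<r/2$. ∎

### 4.2. The lower bound in Theorem 1.2

Fix an integer $k_0$, to be chosen below. List the indices $k\ge k_0$ with $a_k>0$ in decreasing order of $a_k$, which is possible because $a_k\to0$. Accept an index if its distance from all previously accepted indices exceeds $m$. Call the accepted set $S$.

Each listed $k$ is within distance $m$ of some $k'\in S$ with $a_{k'}\ge a_k$. Hence, as $n\to\infty$,
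$$\sum_{k_0\le k\le n}a_k\le(2m+1)\sum_{k\in S,\ k\le n}a_k+o(1).\tag{4.3}$$
Build the surfaces of Section 4.1 from $S=\{k_1<k_2<\cdots\}$. With $N$ from Lemma 4.2, write $b:=b_N\le C\sqrt{\log d}$.

*Proof of the lower bound in Theorem 1.2.* Consider any $R$-family in $\Sigma_1\cap\{|x|\ge R/100\}$, and suppose that $k_j$ is fine at $R$. Set
$$w_\sigma:=\Lambda_j^{-1}(\psi_1\circ\cdots\circ\psi_j)^{-1}(x_\sigma)\in\Sigma_{j+1}/\Lambda_j.$$
Let $Z$ be a maximal $1/d$-separated subset of $\Sigma_{j+1}/\Lambda_j$, and let $y_\sigma\in Z$ be a nearest point to $w_\sigma$.

The maps at finer scales move points by at most $d^{-2}\Lambda_j$ in total. Therefore
$$|x_\sigma/\Lambda_j-w_\sigma-h_j(w_\sigma)|\le d^{-2},\qquad|x_\sigma/\Lambda_j-y_\sigma|\le1.$$
Since $|x_\sigma|\ge6\Lambda_j$, we also have $|y_\sigma|\ge5$. Lemma 4.1 gives $f_{k_j}(x_\sigma)\ge a_{k_j}Y(y_\sigma)$, where $Y$ is formed from $g_{k_j}$.

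Condition on $\Sigma_{j+1}$ and apply Lemma 2.2 to $-Y/8$. By (4.2), simultaneously for all these families,
$$\int f_{k_j}(x_\sigma)\,d\sigma\ge a_{k_j}\big(c\sqrt d-8b-\Theta_{k_j,R}\big),$$
where $\Theta_{k_j,R}$ satisfies the $L^2$ bound in (2.2).

If $k\notin S$, then $f_k$ is independent of $\Sigma_1$, so (2.2) applies with $\mathcal E=\Sigma_1$. Sum over $k$, using (3.5), (4.3) and Lemma 2.3. Almost surely, along powers of two and uniformly over the families,
$$\int f(x_\sigma)\,d\sigma\ge\beta\sum_{\substack{k\ge k_0\\k\text{ fine}}}a_k-Cb\sum_{k<k_0}a_k-o(1),\tag{4.4}$$
where
$$\beta:=\frac{c\sqrt d-8b}{2m+1}-Cb.$$
For large $d$, $\beta$ is at least an absolute multiple of $\sqrt d/\log d$.

Fix $\ell<\beta A$. By (3.5), we can choose $k_0$ so negative that the right side of (4.4) eventually exceeds $\ell$. Then, almost surely, the following holds for all large powers of two $R$:

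$(*)$ Every continuum in $\Sigma_1\cap\{R/100\le|x|\le R\}$ of diameter at least $R/50$ contains a point where $f>\ell$.

We transfer this statement to the plane. Let $\rho$ be a large power of two, and let $\Gamma\subset\Pi\cap\{\rho\le|x|\le6\rho\}$ be a continuum of diameter at least $\rho$. The maps $\psi_j$ with $\Lambda_j>6\rho$ are applied first, and they fix $\Gamma$. At most one $\Lambda_j$ lies in $[\rho/10,6\rho]$. The remaining maps move points by at most $\rho/20$ in total.

Thus $\Xi_1(\Gamma)$ has diameter at least $0.4\rho$ and lies in $\{0.4\rho\le|x|\le10\rho\}$. By $(*)$ with $R=16\rho$, the set $\Gamma$ is not contained in $\{f\circ\Xi_1\le\ell\}$.

Planar duality now shows that, for every large power of two $\rho$, the set $\{f\circ\Xi_1>\ell\}$ contains

- a left-right crossing of $[\rho,4\rho]\times[\rho,2\rho]$;
- a top-bottom crossing of $[2\rho,4\rho]\times[\rho,4\rho]$.

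The second crossing meets the first, and also meets the left-right crossing at scale $2\rho$. Their union over all large $\rho$ is connected and unbounded. Its image under the homeomorphism $\Xi_1$ is an unbounded connected subset of $\{f>\ell\}$.

Hence $\ell_c\ge\beta A$. If $A=\infty$, the argument applies to every integer $\ell$, which proves the last assertion of the theorem. ∎

## References

[B] V. I. Bogachev, *Gaussian Measures*, American Mathematical Society, 1998.

[BLM] J. Bricmont, J. L. Lebowitz and C. Maes, Percolation in strongly correlated systems: the massless Gaussian field, *J. Stat. Phys.* 48 (1987).

[CR] M. Campanino and L. Russo, An upper bound on the critical percolation probability for the three-dimensional cubic lattice, *Ann. Probab.* 13 (1985).

[DGZ] J. Ding, E. Gwynne and Z. Zhuang, Percolation of thick points of the log-correlated Gaussian field in high dimensions, preprint, 2024.

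[DRRV] H. Duminil-Copin, A. Rivera, P.-F. Rodriguez and H. Vanneuville, Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\ge3$, *Ann. Probab.* 51 (2023).

[F] H. Federer, Curvature measures, *Trans. Amer. Math. Soc.* 93 (1959).

[M1] S. Muirhead, A sprinkled decoupling inequality for Gaussian processes and applications, arXiv:2302.06309.

[M2] S. Muirhead, Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition, arXiv:2206.10724.

[MRV] S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. Köhler-Schindler, The phase transition for planar Gaussian percolation models without FKG, arXiv:2010.11770.

[MS] S. Muirhead and F. Severo, Percolation of strongly correlated Gaussian fields I. Decay of subcritical connection probabilities, arXiv:2206.10723.

[MSt] S. A. Molchanov and A. K. Stepanov, Percolation in random fields I, II, *Theoret. Math. Phys.* 55 (1983).

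[R] B. Ráth, A short proof of the phase transition for the vacant set of random interlacements, *Electron. Commun. Probab.* 20 (2015).

[RS] P.-F. Rodriguez and A.-S. Sznitman, Phase transition and level-set percolation for the Gaussian free field, *Comm. Math. Phys.* 320 (2013).

[S] F. Severo, Sharp phase transition for Gaussian percolation in all dimensions, arXiv:2105.05219.

[Sz] A.-S. Sznitman, Decoupling inequalities and interlacement percolation on $G\times\mathbb Z$, *Invent. Math.* 187 (2012).
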